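\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{announced}{Theorem \ref{main}}
\newcommand{\HH}{\mathbb{H}^n}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\diam}{diam}

\title{Integrable measure equivalence rigidity for hyperbolic manifolds with geodesic boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a finitely generated group which is integrably measure equivalent to the fundamental group of a compact hyperbolic $n$--manifold with non-empty totally geodesic boundary, $n\geq3$, is virtually isomorphic to that group.
\end{abstract}

\section{Introduction}

This paper extends the rigidity theorem of Bader, Furman and Sauer \cite{BFS} from hyperbolic lattices to a class of groups of infinite covolume. Their theorem says that, for $n\geq3$, a finitely generated group which is integrably measure equivalent to a lattice in $\Isom(\HH)$ is itself such a lattice, up to a finite kernel.

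We first recall the terms involved. A \emph{coupling} of finitely generated groups $G$ and $H$ is a non-zero standard $\sigma$--finite measure space $(\Omega,m)$ with a measure preserving action of $G\times H$, such that each factor acts freely with a fundamental domain of finite measure. A fundamental domain $X$ for $H$ determines a cocycle $\alpha:G\times X\to H$, by the condition $(g,\alpha(g,\omega))\omega\in X$. A fundamental domain $Y$ for $G$ determines a cocycle $\beta:H\times Y\to G$ in the same way. The coupling is \emph{integrable} if $X$ and $Y$ can be chosen so that the word lengths of $\alpha(g,\cdot)$ and $\beta(h,\cdot)$ are integrable for all $g$ and $h$. The groups are then called \emph{integrably measure equivalent}. This is an equivalence relation. It holds between \emph{virtually isomorphic} groups, meaning groups which become isomorphic on passing to subgroups of finite index and quotients by finite normal subgroups.

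Besides lattices, \cite{BFS} treats closed surface groups. Bowen \cite{Bowen} showed that an accessible group which is integrably measure equivalent to a free group is virtually free. The question left by these results is whether rigidity persists for one-ended Zariski dense discrete subgroups of $\Isom(\HH)$ of infinite covolume. The basic examples are the fundamental groups of compact hyperbolic manifolds with totally geodesic boundary. In dimension $3$ these are, by Thurston's hyperbolization theorem, all the groups of compact acylindrical hyperbolizable manifolds whose boundary is non-empty, incompressible and contains no torus. For such groups rigidity under quasi-isometry has been known for a long time, by work of Kapovich, Kleiner, Leeb and Schwartz, of Frigerio \cite{Frigerio}, and of Bonk, Kleiner and Merenkov \cite{BKM}. As far as we know, the measured question was open for all of them. We answer it in every dimension.

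\begin{announced}
Let $M$ be a compact connected oriented hyperbolic $n$--manifold with non-empty totally geodesic boundary, where $n\geq3$. Let $G=\pi_1(M)$, and let $\Lambda$ be the isometry group of the universal cover of $M$. If $\Omega$ is an integrable coupling of $G$ with a finitely generated group $H$, then there are a homomorphism $\rho:H\to\Lambda$, with finite kernel and image of finite index, and a measurable map $\Psi:\Omega\to\Lambda$, such that
\[
\Psi((g,h)\omega)=g\,\Psi(\omega)\,\rho(h)^{-1}
\]
almost everywhere. In particular $H$ is virtually isomorphic to $G$.
\end{announced}

The conclusion is stronger than the one for lattices, since incommensurable cocompact lattices are integrably measure equivalent.

The proofs for quasi-isometries use the induced homeomorphism of limit sets to recognize the boundary of $M$, and then double along it. No such homeomorphism is known in advance for a coupling. Instead we use the method by which Reeves, Scott and Swarup \cite{RSS} prove their form of Johannson's Deformation Theorem \cite{Johannson}, and which goes back to Swarup \cite{Swarup}. Suppose that $M$ is homotopy equivalent to $N$, and that $t$ is a component of $\partial M$. In the absence of annuli, $H^1_c$ vanishes for the cover of $M$ belonging to $t$. It therefore vanishes for the corresponding cover of $N$, and duality forces the class of $t$ to be carried by the boundary of that cover.

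We carry out this argument for couplings. The step which needs a new proof is the invariance of $H^1_c$, since the cocycle to be transported has random and unbounded multiplicity. It is replaced by a count of projections (Lemma \ref{projections}), whose linear bound is just what integrability can absorb. The main theorem is proved in section \ref{proof}. In section \ref{applications} we apply it to groups with Sierpi\'nski carpet boundary and to orbit equivalence, and describe the limits of the method.

\section{Proof of the main result}\label{proof}

Until Theorem \ref{main}, $M$ and $N$ are compact connected oriented hyperbolic manifolds of the same dimension $n\geq3$, with non-empty totally geodesic boundary, and $\Omega$ is an integrable coupling of $G=\pi_1(M)$ and $H=\pi_1(N)$. The universal covers are convex subsets $C$ and $C'$ of $\HH$. Their boundary components are hyperplanes, which we call \emph{walls}. The letter $P$ always denotes a wall of $C$, and $Q$ a wall of $C'$.

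The distance between distinct walls of $C$ is bounded below by a positive constant. So the spheres $\partial_\infty P$ are disjoint, and a ball of given radius meets boundedly many walls. We orient $P$ as part of $\partial C$, and write $\pi_P$ for the nearest point projection to $P$. The same conventions apply to $C'$. The letter $K$ denotes various constants depending only on $M$ and $N$.

Choose invariant triangulations $T$ and $T'$ of $C$ and $C'$ by geodesic simplices, and order the vertices of each simplex invariantly. Let $V$ and $V'$ be the vertex sets, and let $K_0$ bound the diameters of the simplices. We let $H$ act trivially on $C$, and $G$ act trivially on $C'$.

Let $A$ be an invariant set of simplices of $T$ or of $T'$, and let $\phi$ be a $(G\times H)$--invariant measurable function on $\Omega\times A$. We write $\E_a\phi(a)$ for its integral over a fundamental domain of $G\times H$. For simplices of $T$, this is the sum of $\int_X\phi(\omega,a)\,dm$ over representatives $a$ of the finitely many orbits. We usually suppress $\omega$, and we discard invariant null sets without comment. Two facts will be used repeatedly.

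The first is the \emph{mass transport principle} (compare \cite{BLPS}). For two such sets $A$ and $B$, and an invariant function $\phi$ on $\Omega\times A\times B$,
\[
\E_a\sum_b\phi(a,b)=\E_b\sum_a\phi(a,b),
\]
provided that $\phi$ is non-negative or that either side is finite for $|\phi|$. Indeed both sides are integrals of $\phi$ over fundamental domains in $\Omega\times A\times B$.

The second is \emph{recurrence}. If $\phi$ is a real valued invariant function on $\Omega\times(V\cap\partial C)$, then every wall $P$ contains an infinite set of vertices on which $\phi$ is bounded. This is Poincar\'e recurrence for a non-trivial element of the stabilizer of $P$, acting on the finite measure space $\Omega/H$. The same holds in $C'$.

Fix a vertex $o'\in V'$ and representatives $x_i$ of $V/G$. There is a unique family of maps $f=f_\omega:V\to V'$ with $f_\omega(x_i)=o'$ for $\omega\in X$, and with
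\[
f_{(g,h)\omega}(gx)=hf_\omega(x).
\]
For $\omega\in X$ we have $f_\omega(g^{-1}x_i)=\alpha(g,\omega)^{-1}o'$. So integrability gives
\begin{equation}\label{integrable}
\int_Xd(o',f_\omega x)\,dm<\infty\quad(x\in V),\qquad\E_\sigma\diam f(\sigma)<\infty,
\end{equation}
where $\sigma$ ranges over the simplices of $T$, regarded as tuples of vertices. In the same way $Y$ gives maps $f':V'\to V$. We assume no relation between $f$ and $f'$.

Let $[s]$ denote the convex hull of a tuple $s$ of at most $n+1$ points. It lies within a bounded distance of its edges. So for fixed $R$, the number of vertices within distance $R$ of $[s]$ is at most a constant times $1+\diam s$. For $y\in V'$, let $F_y^R\subset V$ consist of the vertices of all simplices $\sigma$ with $d(y,[f\sigma])\leq R$. By (\ref{integrable}) and mass transport,
\begin{equation}\label{congestion}
\E_y|F_y^R|<\infty.
\end{equation}
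In particular all the sets $F_y^R$ are finite.

We need three lemmas of hyperbolic geometry. The first is a form of the linear estimates for chains used in \cite{BFS}. Let $B_k(V')$ be the free abelian group on $(k+1)$--tuples of vertices, with the usual boundary operator and the $\ell^1$ norm. It contains the simplicial $k$--chains of $T'$.

\begin{lemma}\label{subdivision}
In degrees at most $n-1$, there are an $H$--equivariant chain map $\psi$ from $B_*(V')$ to the simplicial chains of $T'$, and $H$--equivariant homomorphisms $D:B_k(V')\to B_{k+1}(V')$, with the following properties.
\begin{enumerate}
\item $\psi-\mathrm{id}=\partial D+D\partial$.
\item $\|\psi s\|+\|Ds\|\leq K(1+\diam s)$ for every tuple $s$.
\item $\psi s$ is supported within a fixed distance $K_1$ of $[s]$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $H$ acts freely on tuples, we can define the maps on orbit representatives, by induction on the degree. In degree $0$ take $\psi=\mathrm{id}$ and $D=0$. In degree $1$ let $\psi s$ be an edge path through the simplices which meet the segment $[s]$, with no repeated vertex.

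In degree $k\geq2$, the cycle $\psi\partial s$ has dimension at least $1$, has norm at most $K(1+\diam s)$, and lies in a bounded neighbourhood of $[s]$ in $C'$. This neighbourhood is convex. Cone the cycle geodesically to a vertex of $s$. In $\HH$, the cone on a chain of dimension $j\geq1$ has volume at most $1/j$ times that of the chain. The Federer--Fleming deformation theorem \cite[Theorem 10.3.3]{Epstein} replaces the cone by a simplicial chain with the same boundary, of norm at most $K$ times its volume, and supported in the simplices which it meets. Let $\psi s$ be this chain.

Finally, for $k\geq1$, obtain $Ds$ from the cycle $\psi s-s-D\partial s$ by prefixing the first vertex of $s$ to each of its tuples.
\end{proof}

For an $n$--tuple $s$ of points of $C$, let $a_P(s)$ be the signed volume of the geodesic simplex in $P$ with vertices $\pi_P(s)$. This is a cocycle of degree $n-1$, and $a_{gP}(gs)=a_P(s)$ for $g\in G$.

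\begin{lemma}\label{volume}
For every $n$--tuple $s$ in $C$, we have $\sum_P|a_P(s)|\leq K$.
\end{lemma}

\begin{proof}
The projection $\pi_P$ maps $[s]$ onto $[\pi_Ps]$, as one sees in the Klein model. At a point $z$ it multiplies $(n-1)$--dimensional volume by at most $(\cosh d(z,P))^{1-n}$. Seen from $z\in C$, the half-spaces beyond the walls occupy disjoint caps, whose angular radii satisfy $\sin\theta_P=1/\cosh d(z,P)$. Hence $\sum_P(\cosh d(z,P))^{1-n}\leq K$. Now integrate over $[s]$, whose $(n-1)$--dimensional volume is bounded because $n-1\geq2$.
\end{proof}

In the next lemma the obvious bound is $|F|^2$. The linear bound comes from the count of branch points in a tree, as for compressed quadtrees (compare \cite{CK}).

\begin{lemma}\label{projections}
For every finite subset $F$ of $C$, the union of the sets $\pi_P(F)$, taken over the walls $P$ which meet $F$, can be covered by $K|F|$ balls of radius $K$.
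\end{lemma}

\begin{proof}
Use the upper half-space model, with $\infty$ on the boundary of no wall which meets $F$. To each half-open dyadic cube $I\subset\mathbb{R}^{n-1}$ of side $\ell$ associate the \emph{box} $I\times[\ell,2\ell)$. The boxes are isometric and partition $\HH$, and a ball of given radius meets boundedly many of them. The parent of a box is the box immediately above it, so each box has $2^{n-1}$ children. The upward vertical ray from a point passes through the box containing that point, and then through its ancestors.

Let $\mathcal{S}$ be the forest of boxes met by the rays from the points of $F$. Call a box of $\mathcal{S}$ \emph{special} if it contains a point of $F$, or has at least two children in $\mathcal{S}$. Every leaf of $\mathcal{S}$ contains a point of $F$, so there are at most $2|F|$ special boxes.

Fix a wall $P$ which meets $F$, and put $p=\pi_P(\infty)$. There are universal constants $\delta$ and $K_2$ with the following standard property. If $d(\pi_Pz,p)\geq K_2$, then the ray from $z$ passes first through a point $z_1$ within $\delta$ of $\pi_Pz$, and later through a point $z_2$ within $\delta$ of $p$. One ball covers the projections of the other points of $F$, so we consider only points $z\in F$ of this kind.

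Let $\mathcal{S}_P$ be the subforest of boxes which meet one of the segments $[z_1,z_2]$. By convexity, all these boxes meet the $\delta$--neighbourhood of $P$. Let $s_P$ be the number of special boxes which meet that neighbourhood. The roots of $\mathcal{S}_P$ come within $\delta$ of $p$, and its branch points are special. So $\mathcal{S}_P$ has at most $K(1+s_P)$ leaves.

Given $z$, let $b$ be the lowest box of $\mathcal{S}_P$ on its ray. Then $b$ meets $[z,z_1]$, and it is at bounded distance from $P$. The segment $[z,z_1]$ lies within $\delta$ of the perpendicular $[z,\pi_Pz]$, so $b$ is at bounded distance from $\pi_Pz$. If $b$ is not special, then it does not contain $z$, and its only child in $\mathcal{S}$ is the one on the ray from $z$. That child is not in $\mathcal{S}_P$, so $b$ is a leaf of $\mathcal{S}_P$.

Thus $\pi_P(F)$ is covered by $K(1+s_P)$ balls of radius $K$. At most $|F|$ walls meet $F$, and each box comes within $\delta$ of boundedly many walls. So the sum of the numbers $1+s_P$ is at most $K|F|$.
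\end{proof}

We can now transport the fundamental class of a wall. For an $(n-1)$--simplex $\sigma$ of $\partial C$, let $\epsilon(\sigma)=\pm1$ compare its ordering with the orientation of its wall. Put
\[
Z_P=\sum_{\sigma\subset P}\epsilon(\sigma)\,\psi(f\sigma).
\]
The finiteness of the sets $F_y^R$ shows that this sum, and the corresponding sum over the $(n-2)$--simplices of $P$, are locally finite. So $Z_P$ is a locally finite $(n-1)$--cycle in $T'$. Write $Z_P(\tau)$ for its coefficient on a simplex $\tau$. By Lemma \ref{subdivision} and mass transport,
\begin{equation}\label{mass}
\E_\tau\sum_P|Z_P(\tau)|<\infty.
\end{equation}

Poincar\'e duality in $\HH$ gives $Z_P$ a winding number $u_P$. This is a locally constant integer valued function on the complement of the support of $Z_P$, whose jump across each $\tau$ is $Z_P(\tau)$. It is unique up to an additive constant. We write $u_P(Q)$ for its value on the open half-space beyond $Q$.

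Our first task is to see that the class of $P$ has not been lost. The pairing of an integrable cycle with a bounded volume cocycle follows \cite{BFS}.

\begin{proposition}\label{nonzero}
For each $P$, the numbers $u_P(Q)$ are not all equal.
\end{proposition}

\begin{proof}
Let $\chi(P)$ be $1$ if they are all equal, and $0$ otherwise. When $\chi(P)=1$, normalize $u_P$ so that all $u_P(Q)$ are zero. These definitions are measurable and invariant. Let $\sigma$ range over the $(n-1)$--simplices of $\partial C$, and let $P$ denote the wall containing $\sigma$. It suffices to prove the vanishing of
\[
I=\E_\sigma\,\chi(P)\,\epsilon(\sigma)\,a_P(\sigma)=\E_\sigma\,\chi(P)\operatorname{vol}(\sigma).
\]

Let $D_0$ be the usual prism homotopy on tuples, with $f'f-\mathrm{id}=\partial D_0+D_0\partial$. It sends a tuple of length $j$ to a chain of norm at most $j$. For an $(n-2)$--simplex $e$ of $P$, put
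\[
\eta(e)=a_P(f'Dfe+D_0e).
\]
As $a_P$ is a cocycle,
\[
a_P(f'\psi f\sigma)-a_P(\sigma)=\eta(\partial\sigma).
\]
Lemmas \ref{subdivision} and \ref{volume}, with (\ref{integrable}), show that $\E_e|\eta(e)|$ is finite. Each $e$ occurs twice, with opposite signs, in the chains $\epsilon(\sigma)\partial\sigma$. So mass transport gives $\E_\sigma\,\chi(P)\epsilon(\sigma)\eta(\partial\sigma)=0$. Expanding $\psi f\sigma$ and using mass transport once more, we obtain
\begin{equation}\label{pairing}
I=\E_\tau\sum_P\chi(P)\,Z_P(\tau)\,a_P(f'\tau),
\end{equation}
where $\tau$ ranges over the $(n-1)$--simplices of $T'$.

Truncate $u_P$ to a function $u_P^k$ with values in $[-k,k]$, and let $Z_P^k(\tau)$ be its jump across $\tau$. Then $|Z_P^k(\tau)|\leq|Z_P(\tau)|$, and $Z_P^k(\tau)\to Z_P(\tau)$ as $k\to\infty$. By (\ref{mass}) and dominated convergence, it suffices to show that the right side of (\ref{pairing}) vanishes with $Z_P^k$ in place of $Z_P$.

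Write each jump as the difference of the values of $u_P^k$ on the two sides of $\tau$. The resulting sum converges absolutely, since $|u_P^k|\leq k$ and $\sum_P|a_P|\leq K$. The half-spaces beyond the walls contribute nothing. So we may collect the terms according to the $n$--simplices $\Delta$ of $T'$, oriented by $\HH$. The result is
\[
\pm\,\E_\Delta\sum_P\chi(P)\,u_P^k(\Delta)\,a_P(f'\partial\Delta),
\]
which is zero because $a_P$ is a cocycle.
\end{proof}

Say that a subset of $V$ is \emph{proper over} $P$ if it has only finitely many points in $\pi_P^{-1}(L)$ for each compact $L\subset P$. Equivalently, all its accumulation points at infinity lie in $\partial_\infty P$. The following proposition takes the place of the proper homotopy invariance of $H^1_c$.

\begin{proposition}\label{proper}
For each $P$ and $R$, let $E_P^R$ be the union of those sets $F_y^R$ which meet $P$. Then $E_P^R$ is proper over $P$.
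\end{proposition}

\begin{proof}
For $y\in V'$, let $B_y$ be the set of vertices of $T$ which lie within $K_0$ of $\pi_{P_1}(F_y^R)$ for some wall $P_1$ meeting $F_y^R$. Lemma \ref{projections} gives $|B_y|\leq K|F_y^R|$. By (\ref{congestion}) and mass transport, each vertex of $T$ lies in $B_y$ for only finitely many $y$.

Let $L\subset P$ be compact. If $F_y^R$ meets both $P$ and $\pi_P^{-1}(L)$, then $B_y$ contains one of the finitely many vertices within $K_0$ of $L$. So there are only finitely many such $y$. Each $F_y^R$ is finite, and the result follows.
\end{proof}

Write $Q\prec P$ if, for every $R$, the set $\{x\in V:d(fx,Q)\leq R\}$ is proper over $P$.

\begin{proposition}\label{exists}
For each $P$ there is a wall $Q$ with $Q\prec P$.
\end{proposition}

\begin{proof}
We begin with an observation. Suppose that $R\geq K_0+K_1+1$, and that $x\notin E_P^R$ is a vertex of a simplex $\sigma$. Then
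\begin{equation}\label{miss}
\text{the support of $Z_P$ is at distance more than $R-K_0$ from $[f\sigma]$.}
\end{equation}
For otherwise some vertex $y$ of that support is within $R$ of $[f\sigma]$. It is also within $K_1$ of $[f\sigma_1]$ for a simplex $\sigma_1$ of $P$. Then $F_y^R$ contains $x$ and meets $P$, contrary to the choice of $x$.

Fix one such $R$, and put $E=E_P^R$. By (\ref{miss}), the function $v(x)=u_P(fx)$ is defined on $V-E$, and it takes equal values at adjacent vertices of $V-E$.

Let $\xi\in\partial_\infty C-\partial_\infty P$. By Proposition \ref{proper}, $\xi$ has a half-space neighbourhood $\Pi$ whose $K_0$--neighbourhood misses $E$. Since $\Pi\cap C$ is convex, any two vertices in $\Pi$ are joined by an edge path which avoids $E$. So $v$ is constant on $V\cap\Pi$. These constants define a locally constant function on $\partial_\infty C-\partial_\infty P$.

The set $\partial_\infty C$ is the complement in $S^{n-1}$ of a family of open round caps, one for each wall. For $P_1\neq P$, our function is constant on the sphere $\partial_\infty P_1$, which is connected as $n\geq3$. Extend it by this constant over the cap of $P_1$. The extension is locally constant, since a small round neighbourhood of a point of $\partial_\infty C$ which meets a cap also meets its boundary. It is defined on the complement of the closed cap of $P$, which is connected. So it has a single value $c$. It follows that
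\[
E'=E\cup\{x\in V-E:v(x)\neq c\}
\]
is proper over $P$.

By Proposition \ref{nonzero}, there is a wall $Q$ with $u_P(Q)\neq c$. Given $r\geq0$, put $R'=R+r$. Suppose that $d(fx,Q)\leq r$ and $x\notin E_P^{R'}$. By (\ref{miss}), the ball of radius $r+1$ about $fx$ misses the support of $Z_P$. It meets the open half-space beyond $Q$, so $u_P(fx)=u_P(Q)\neq c$, and $x\in E'$. Thus $\{x:d(fx,Q)\leq r\}$ lies in $E'\cup E_P^{R'}$, which is proper over $P$.
\end{proof}

The next two propositions form our deformation theorem for couplings. They say that the boundaries correspond, and that the correspondence is integrable.

\begin{proposition}\label{bijection}
There is a measurable family of bijections $b=b_\omega$, from the walls of $C$ to the walls of $C'$, such that $b_{(g,h)\omega}(gP)=hb_\omega(P)$.
\end{proposition}

\begin{proof}
Given $Q$, apply recurrence to the function $y\mapsto d(y,f(V))$. It shows that $\{x:d(fx,Q)\leq R\}$ is infinite for some $R$. This set then has an accumulation point at infinity. The spheres $\partial_\infty P$ are disjoint, so there is at most one $P$ with $Q\prec P$.

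Define a relation $P\prec'Q$ in the same way, using $f'$. By symmetry, for each $Q$ there is some $P\prec'Q$, and for each $P$ there is at most one such $Q$. Both relations are measurable and invariant.

We claim that $P_1\prec'Q$ and $Q\prec P$ together imply $P_1=P$. Since $Q$ is determined by $P_1$, the distance $d(fx,Q)$ is an invariant function of $\omega$ and of the vertex $x\in P_1$. We extend it by zero to the walls for which no such $Q$ exists. By recurrence it is bounded on an infinite set of vertices of $P_1$. As $Q\prec P$, this set is proper over $P$. It accumulates on $\partial_\infty P_1$, so $P_1=P$.

Now let $P$ be any wall. Choose $Q\prec P$ by Proposition \ref{exists}, and then choose $P_1\prec'Q$. The claim gives $P\prec'Q$. So each $P$ has exactly one partner $b(P)$ with $P\prec'b(P)$, and this partner satisfies $b(P)\prec P$. The same argument with $M$ and $N$ exchanged produces the inverse of $b$.
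\end{proof}

\begin{proposition}\label{distance}
For each $P$, the integral $\int_Xd(o',b_\omega P)\,dm$ is finite.
\end{proposition}

\begin{proof}
Let $x$ range over the vertices of $\partial C$, and let $P$ denote the wall containing $x$. By (\ref{integrable}), it suffices to prove that $\E_x\,d(fx,bP)$ is finite.

Choose a Borel $H$--equivariant map $\kappa:C'\to V'$ which moves points by at most $K_0$. The map $x\mapsto\kappa\pi_{bP}(fx)$ has finite fibres, by mass transport.

Let $\nu$ be the invariant measure on open half-spaces of $\HH$, normalized so that those which contain $z$ but not $z'$ have measure $d(z,z')$. Let $\mathcal{H}_Q$ be the set of half-spaces at distance at least $1$ from $Q$. Then
\begin{equation}\label{crofton}
d(z,Q)\leq2+K\,\nu\{\Pi\in\mathcal{H}_Q:z\in\Pi\}.
\end{equation}
To see this, use the half-spaces containing $z$ whose boundaries cross $[z,\pi_Qz]$ at distance at least $2$ from $Q$, at an angle within a small fixed amount of a right angle.

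Each $\Pi\in\mathcal{H}_{bP}$ has bounded projection to $bP$. So the set $A_\Pi$ of vertices $x\in P$ with $fx\in\Pi$ is finite. The $1$--skeleton of $P$ has bounded degree and is quasi-isometric to $\mathbb{H}^{n-1}$, so it is non-amenable. Hence
\begin{equation}\label{cheeger}
|A_\Pi|\leq K\,\#\{\text{edges of $P$ with exactly one end in $A_\Pi$}\}.
\end{equation}

Label $\Pi\in\mathcal{H}_Q$ by the image under $\kappa$ of the point of $Q$ nearest to $\Pi$. Let $\phi_1(x,y)$ be the measure of the set of $\Pi\in\mathcal{H}_{bP}$ which have label $y$ and contain $fx$. For an edge $e$ of $P$, let $\phi_2(e,y)$ be the measure of the set of those which have label $y$ and contain exactly one end of $fe$. Integrating (\ref{cheeger}) and summing over $P$ gives $\sum_x\phi_1(x,y)\leq K\sum_e\phi_2(e,y)$ for every $y$. Two applications of mass transport now give
\[
\E_x\sum_y\phi_1(x,y)\leq K\,\E_e\sum_y\phi_2(e,y)\leq2K\,\E_e\diam f(e)<\infty.
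\]
The result follows from (\ref{crofton}).
\end{proof}

It is now possible to double the coupling. We use the following statement, which is \cite[Theorem 1.1]{BFS} combined with Mostow rigidity. If $\Gamma$ and $\Gamma'$ are cocompact lattices in $\Isom(\HH)$, with $n\geq3$, and $\widehat\Omega$ is an integrable coupling of them, then there is a measurable map $\Phi:\widehat\Omega\to\Isom(\HH)$ with
\begin{equation}\label{taut}
\Phi((\gamma,\gamma')\widehat\omega)=\gamma\,\Phi(\widehat\omega)\,\gamma'^{-1}.
\end{equation}

\begin{proposition}\label{isometry}
There is a measurable map $\Phi:\Omega\to\Isom(\HH)$ such that $\Phi((g,h)\omega)=g\Phi(\omega)h^{-1}$ and $\Phi(\omega)(C')=C$.
\end{proposition}

\begin{proof}
Let $W$ be the group generated by the reflections $r_P$ in the walls of $C$. It is the free product of the groups $\langle r_P\rangle$, and it has $C$ as a fundamental domain. So $\Gamma=W\rtimes G$ is a cocompact lattice, generated by $G$ and finitely many reflections. Define $W'$ and $\Gamma'=W'\rtimes H$ in the same way.

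The bijection $b_\omega$ induces an isomorphism $b_\omega:W\to W'$, and
\[
b_{(g,h)\omega}(gwg^{-1})=hb_\omega(w)h^{-1}.
\]
Give $\widehat\Omega=\Omega\times W'$ the product of $m$ and counting measure. For $g\in G$, $w\in W$, $h\in H$ and $w'\in W'$, put
\begin{align*}
g(\omega,u)&=(g\omega,u), & w(\omega,u)&=(\omega,u\,b_\omega(w)^{-1}),\\
h(\omega,u)&=(h\omega,huh^{-1}), & w'(\omega,u)&=(\omega,w'u).
\end{align*}
The equivariance of $b$ shows that these formulae define commuting measure preserving actions of $\Gamma$ and $\Gamma'$. Both actions are free, with fundamental domains $Y\times\{1\}$ and $X\times\{1\}$ respectively.

On $X\times\{1\}$, the cocycle of $\Gamma$ restricts to $\alpha$ on $G$, and sends $r_P$ to $r_{b_\omega P}$. This reflection moves $o'$ by $2d(o',b_\omega P)$. Word length in $\Gamma'$ is bounded by an affine function of displacement. So by Proposition \ref{distance}, the cocycle is integrable on generators, and hence on all of $\Gamma$. By symmetry the other cocycle is integrable too.

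Take $\Phi$ as in (\ref{taut}), and restrict it to $\Omega\times\{1\}$. Since $r_P(\omega,1)=r_{bP}(\omega,1)$, we have $r_P\Phi(\omega)=\Phi(\omega)r_{bP}$. Thus $\Phi(\omega)$ carries $bP$ to $P$, for every $P$. It therefore maps the walls of $C'$ onto those of $C$, and so maps $C'$ onto $C$.
\end{proof}

Before stating the theorem again, we record two properties of $\Lambda=\Isom(C)$. First, $\Lambda$ is discrete. Its identity component preserves every wall, and so fixes the feet on a wall $P$ of the perpendiculars from the other walls. These feet span $P$, because the stabilizer of $P$ acts cocompactly on it. So the identity component is trivial. As $G$ acts cocompactly on $C$, it has finite index in $\Lambda$.

Second, every $\lambda\neq1$ in $\Lambda$ has infinitely many conjugates under $G$. Otherwise $\lambda$ centralizes a subgroup of finite index in $G$, and so fixes $\partial_\infty C$ pointwise. This is impossible, as $\partial_\infty C$ lies in no sphere of codimension one.

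The passage from self-couplings to arbitrary couplings is due to Furman \cite{Furman}; see also \cite{Kida} and \cite{BFS}. We include the short argument.

\begin{theorem}\label{main}
Let $M$ be a compact connected oriented hyperbolic $n$--manifold with non-empty totally geodesic boundary, where $n\geq3$. Let $G=\pi_1(M)$, and let $\Lambda$ be the isometry group of the universal cover of $M$. If $\Omega$ is an integrable coupling of $G$ with a finitely generated group $H$, then there are a homomorphism $\rho:H\to\Lambda$, with finite kernel and image of finite index, and a measurable map $\Psi:\Omega\to\Lambda$, such that
\[
\Psi((g,h)\omega)=g\,\Psi(\omega)\,\rho(h)^{-1}
\]
almost everywhere. In particular $H$ is virtually isomorphic to $G$.
\end{theorem}

\begin{proof}
The quotient of $\Omega\times\Omega$ by the diagonal action of $H$ is a coupling of $G$ with itself. The second copy of $G$ has fundamental domain $X\times Y$, with cocycle $\beta(\alpha(g,\omega_1),\omega_2)$. The cocycle identity bounds $\int_Y|\beta(h,\cdot)|$ by a constant times the word length $|h|$. So this cocycle is integrable, by Fubini's theorem, and by symmetry so is the other one.

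Proposition \ref{isometry}, with $N=M$, now gives an $H$--invariant map $\Phi:\Omega\times\Omega\to\Lambda$ with
\[
\Phi(g_1\omega_1,g_2\omega_2)=g_1\Phi(\omega_1,\omega_2)g_2^{-1}.
\]
Consider the map
\[
J(\omega_1,\omega_2,\omega_3)=\Phi(\omega_1,\omega_2)\,\Phi(\omega_2,\omega_3)\,\Phi(\omega_1,\omega_3)^{-1}.
\]
It is invariant under the diagonal action of $H$, and under the actions of $G$ on the second and third variables. The quotient by these actions has finite measure, and the action of $G$ on the first variable conjugates $J$. So the distribution of $J$ is a finite measure on $\Lambda$ which is invariant under conjugation by $G$. It must be concentrated at $1$.

By Fubini's theorem, we can choose $\omega_0$ so that $\Psi(\omega)=\Phi(\omega,\omega_0)$ is $G$--equivariant and satisfies $\Phi(\omega_1,\omega_2)=\Psi(\omega_1)\Psi(\omega_2)^{-1}$ almost everywhere. The $H$--invariance of $\Phi$ then says that $\Psi(h\omega)^{-1}\Psi(\omega)$ is almost everywhere equal to a constant $\rho(h)$. The map $\rho$ is a homomorphism, and $\Psi$ has the required equivariance.

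Choose $\lambda$ so that $\Omega_\lambda=\Psi^{-1}(\lambda)$ has positive measure. Its $G$--translates are disjoint, so its measure is finite. It is preserved by $\ker\rho$, and $H$ has a fundamental domain, so $\ker\rho$ is finite.

For $g\in G$, the image of $g\Omega_\lambda$ in $\Omega/H$ has measure $m(\Omega_\lambda)/|\ker\rho|$. These images are disjoint for distinct cosets $g\lambda\rho(H)$. As $\Omega/H$ has finite measure, there are only finitely many such cosets. So $G\cap\lambda\rho(H)\lambda^{-1}$ has finite index in $G$, and $\rho(H)$ has finite index in $\Lambda$.
\end{proof}

\section{Carpet groups and orbit equivalence}\label{applications}

Theorem \ref{main} classifies the groups considered here.

\begin{corollary}
Two compact connected hyperbolic manifolds of dimension at least $3$, with non-empty totally geodesic boundary, have integrably measure equivalent fundamental groups if and only if they have isometric finite covers.
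\end{corollary}

\begin{proof}
We may assume that both are oriented. If the groups are integrably measure equivalent, then they are virtually isomorphic. The cohomological dimension of each is one less than the dimension of the manifold, so the dimensions agree. Proposition \ref{isometry} identifies the universal covers, and both groups have finite index in the isometry group of this space. The converse is immediate.
\end{proof}

In dimension $3$ the class of groups has an intrinsic description. Kapovich and Kleiner \cite{KK} showed that Cannon's conjecture implies the following statement: a hyperbolic group whose boundary is the Sierpi\'nski carpet acts properly and cocompactly on a convex subset of $\mathbb{H}^3$ with non-empty totally geodesic boundary. A proof of Cannon's conjecture is given in the recent preprint \cite{Cannon}. Nothing else in this paper depends on that preprint, and for convex cocompact Kleinian groups the statement follows from Thurston's hyperbolization theorem.

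\begin{corollary}
Let $G$ be a convex cocompact Kleinian group whose limit set is a Sierpi\'nski carpet. Then every finitely generated group which is integrably measure equivalent to $G$ is virtually isomorphic to $G$. Granting \cite{Cannon}, the same holds for every hyperbolic group whose boundary is a Sierpi\'nski carpet.
\end{corollary}

\begin{proof}
By the statement just quoted and Selberg's lemma, $G$ is virtually isomorphic to a group to which Theorem \ref{main} applies.
\end{proof}

The map $\Psi$ also gives rigidity for actions, with no hypothesis of mixing or spectral gap.

\begin{corollary}
Let $G$ be as in Theorem \ref{main}. Suppose that free ergodic probability measure preserving actions of $G$ and of a finitely generated group $H$ are orbit equivalent, and that both cocycles are integrable. Then they are virtually conjugate. That is, they are induced from actions of subgroups $G_0$ and $H_0$ of finite index, and the action of $G_0$ is conjugate to the quotient of that of $H_0$ by a finite normal subgroup.
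\end{corollary}

\begin{proof}
The orbit equivalence gives an integrable coupling $\Omega$ in which the two actions are $\Omega/H$ and $\Omega/G$. Take $\Omega_\lambda$ as in the proof of Theorem \ref{main}, and let $L=\{(g,h):g\lambda=\lambda\rho(h)\}$. The elements of $L$ preserve $\Omega_\lambda$, and all other elements of $G\times H$ move it off itself. The projections $G_0$ and $H_0$ of $L$ have finite index, with $H_0\cong L$ and $G_0\cong L/\ker\rho$. By ergodicity, $\Omega/G$ is induced from the action of $H_0$ on $\Omega_\lambda$, and $\Omega/H$ is induced from the action of $G_0$ on $\Omega_\lambda/\ker\rho$.
\end{proof}

It may help to set section \ref{proof} beside Lemma 2.2 of \cite{RSS}, which treats a closed boundary component $t$. There the class of $t$ survives in the cover $N_t$ because the map is a homotopy equivalence. Here its survival is Proposition \ref{nonzero}, which uses bounded volume. There the absence of annuli gives $H_c^1(M_t)=0$. Here it appears as the connectedness argument in Proposition \ref{exists}. There the vanishing passes to $N_t$ by a proper homotopy equivalence. Here the pullback of the dual cocycle $du_P$ is not known to be integrable, and Proposition \ref{proper} shows that its support is nevertheless proper over $P$. In both arguments, duality then forces a boundary component on the other side.

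Two cases remain outside the theorem. We do not treat Kleinian groups whose manifolds contain essential annuli, where the connectedness argument fails and, as in \cite{Johannson} and \cite{RSS}, only part of the boundary should be preserved. Nor do we claim anything for couplings which are not integrable. Integrability is used in (\ref{congestion}), (\ref{mass}) and Proposition \ref{distance}, as well as in the theorem of \cite{BFS}.

\end{document}
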